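\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[Sup norms on $\GL(n)$]{Sup norms of Hecke--Maass forms on $\GL(n)$ with a saving linear in the rank}
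\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an essentially sharp bound for the number of rational $n\times n$ matrices of bounded denominator near a translate of the orthogonal group. We use it to study sup norms of Hecke--Maass forms for $\GL_n(\Z)$, on compact sets, and for unit groups of division algebras of degree $n$. For a form of Laplace eigenvalue $\lambda^2$, Sarnak's bound is improved by the factor $\lambda^{n^2/(16(n+2))-\eps}$. The saving in the exponent grows linearly with $n$, while the earlier ones tend to zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact locally symmetric space and $\psi$ a joint eigenfunction of its invariant differential operators, with $\Delta\psi=\lambda^2\psi$ and $\lambda\geq1$. Sarnak showed \cite{Sar} that
$$\|\psi\|_\infty\lesssim\lambda^{(\dim X-\rk X)/2}\|\psi\|_2 .$$
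This is attained on spaces of compact type. When $X$ only has finite volume the bound holds on every compact subset $\Omega$, but it can fail near the cusps \cite{BT}. For quotients of $\SL_n(\R)/\SO(n)$ the exponent is $n(n-1)/4$.

If such a quotient is arithmetic and $\psi$ is also an eigenfunction of the Hecke operators, the sup norm problem asks for an estimate
\begin{equation}\label{e:goal}
\|\psi\|_{L^\infty(\Omega)}\lesssim_{\Omega,\eps}\lambda^{\frac{n(n-1)}4-\delta_n+\eps}\|\psi\|_2
\end{equation}
with $\delta_n>0$ as large as possible. Iwaniec and Sarnak \cite{IS} obtained $\delta_2=1/12$ by the amplification method. Holowinsky, Nowland, Ricotta and Royer \cite{HNRR} reached $\delta_3=1/38$ under a restriction on the spectral parameter, and Blomer and Maga \cite{BM} proved that some $\delta_n>0$ is admissible for every $n$. Their argument was made explicit by Gillman \cite{Gil}, who found $\delta_n\gtrsim n^{-cn^6}$, as well as $\delta_3=1/406$ without restriction. For division algebras of prime degree $n$, Toma \cite{Tom} obtained savings that are polynomially small in $n$. See \cite{BP,Mar14} for other groups, and \cite{BHMM} for non-spherical forms on $\GL(n)$.

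All the exponents known to us tend to zero as $n\to\infty$, which leaves open whether the Hecke operators give a saving that is uniform in the rank. In this article we show that they do, and that the saving in fact grows with the rank: \eqref{e:goal} holds with $\delta_n$ of size $n/16$. The arithmetic input is a count of rational matrices that are almost orthogonal, which we state first.

\subsection{Rational matrices near the orthogonal group}

Fix $n\geq2$. Let $D$ be either $M_n(\Q)$ or a central division algebra of degree $n$ over $\Q$ with an identification $D\otimes\R=M_n(\R)$, so that $\det$ is the reduced norm. Let $\cO$ be a maximal order of $D$, equal to $M_n(\Z)$ in the first case. Implied constants may always depend on $n$ and $\cO$.

The one-sided ideals of $\cO$ are principal, by Eichler's theorem \cite[\S34]{Rei}. For $\gamma\in D^\times$ we can therefore define a \emph{denominator} by
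$$q(\gamma)=|\det b|,\qquad\text{where }\ \cO\cap\gamma^{-1}\cO=b\,\cO .$$
For $D=M_n(\Q)$ it is the index of $\Z^n\cap\gamma^{-1}\Z^n$ in $\Z^n$. Given $x,y\in\GL_n(\R)$, we put
$$\cN_{x,y}(H,\eta)=\#\{\gamma\in D^\times:\ q(\gamma)\leq H,\ \ \|y^{-1}\gamma x-k\|\leq\eta\text{ for some }k\in\Or(n)\},$$
where $\|\cdot\|$ is the operator norm.

\begin{thm}\label{t:count}
Let $x,y$ lie in a compact set $\Omega\subset\GL_n(\R)$. For all $H\geq1$ and $0<\eta\leq1$,
$$\cN_{x,y}(H,\eta)\lesssim_{\Omega,\eps}H^\eps\left(H^{n-1}+H^{2n}\eta^{n(n+1)/2}\right).$$
\end{thm}

\begin{remark}
For $D=M_n(\Q)$ both terms are needed. The first is the order of magnitude of the number of rational orthogonal matrices with $q(\gamma)\leq H$, whose graphs are the rational points of an isotropic Grassmannian \cite{FMT}. The second is the volume of the $\eta$-neighborhood of $\Or(n)$ times the density $H^{2n}$ of all rational matrices \cite{Sch}. What matters for us is that the first term takes over as soon as $\eta\leq H^{-2/n}$. The count in \cite{BM} requires $\eta\leq H^{-M}$ with $M$ growing rapidly with $n$, so that approximate equations can be replaced by exact ones.
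\end{remark}

\subsection{Hecke--Maass forms}

Let $S=\GL_n(\R)/\R^\times\Or(n)=\SL_n(\R)/\SO(n)$, let $\Gamma=\cO^\times/\{\pm1\}$, and let $X=\Gamma\backslash S$. This space is compact exactly when $D$ is a division algebra. For $m$ coprime to the discriminant of $D$ we set $\cO(m)=\{a\in\cO:|\det a|=m\}$ and
$$T_mf(x)=\frac1{m^{(n-1)/2}}\sum_{a\in\cO^\times\backslash\cO(m)}f(ax).$$
A \emph{Hecke--Maass form} is a function in $L^2(X)$ that is a joint eigenfunction of the invariant differential operators and of the $T_m$.

\begin{thm}\label{t:sup}
Let $\psi$ be a Hecke--Maass form on $X$ with $\|\psi\|_2=1$ and Laplace eigenvalue $\lambda^2\geq1$. For every compact set $\Omega\subset X$,
$$\|\psi\|_{L^\infty(\Omega)}\lesssim_{\Omega,\eps}\lambda^{\frac{n(n-1)}4-\delta_n+\eps},\qquad\delta_n=\frac{n^2}{16(n+2)}.$$
\end{thm}

Thus $\delta_3=9/80$, $\delta_4=1/6$, and in general $\delta_n>(n-2)/16$. This improves on the exponents above for every $n\geq3$; for $n=2$ it is weaker than \cite{IS}. The spectral parameter need not be regular or tempered, and no bound towards the Ramanujan conjecture is used. On the other hand, we do not track the additional decay near the walls of the Weyl chamber as in \cite{BM}, or the discriminant as in \cite{Tom}.

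\begin{remark}
The following heuristic, which plays no part in the proof, indicates that little is lost in the counting. Suppose that all Hecke returns were perfectly equidistributed, and estimate them in absolute value. An amplifier made of $L$ Hecke operators of degree $L^{2n-2}$ would then multiply Sarnak's bound for $|\psi|^2$ by $L^{-1}+L^{2n-2}\lambda^{-n(n-1)/4}$. The resulting saving is $\frac{n(n-1)}{8(2n-1)}$, which for $n=2$ is that of Iwaniec and Sarnak. It exceeds our $\delta_n$ by less than $3/32$ for every $n$.
\end{remark}

We begin in Section \ref{s:division} with Theorem \ref{t:count} for division algebras, where a Liouville inequality suffices and explains the scale $H^{-2/n}$. This inequality is false for $M_n(\Q)$, and in Section \ref{s:count} we replace it by a non-divergence estimate with sharp exponents on the space of lattices in $\R^{2n}$. Section \ref{s:sup} deduces Theorem \ref{t:sup}, using a version of Sarnak's bound for many points at once and an amplifier built from small primes.

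\section{The case of division algebras}\label{s:division}

The two terms in Theorem \ref{t:count} agree at $\eta=H^{-2/n}$, and $\cN_{x,y}$ increases with $\eta$. Whatever $D$ is, it is therefore enough to prove
\begin{equation}\label{e:reduced}
\cN_{x,y}(H,\eta)\lesssim_{\Omega,\eps}H^{2n+\eps}\eta^{n(n+1)/2}\qquad\text{for }H^{-2/n}\leq\eta\leq1 .
\end{equation}
In this section $D$ is a division algebra.

\begin{lemma}\label{l:liouville}
If $\gamma,\gamma'\in D^\times$ are distinct, then $\|\gamma-\gamma'\|\geq(q(\gamma)q(\gamma'))^{-1/n}$.
\end{lemma}

\begin{proof}
Write $\gamma=ab^{-1}$ and $\gamma'=a'b'^{-1}$ with $a,b,a',b'\in\cO$, $|\det b|=q(\gamma)$ and $|\det b'|=q(\gamma')$. Then
$$\det\begin{pmatrix}a&a'\\ b&b'\end{pmatrix}=\det(\gamma-\gamma')\det b\,\det b' .$$
The left side is the reduced norm of an element of the order $M_2(\cO)$, so it is an integer. The right side is non-zero because $\gamma-\gamma'$ is invertible. Hence $\|\gamma-\gamma'\|^nq(\gamma)q(\gamma')\geq1$.
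\end{proof}

For a small constant $c$ depending on $\Omega$, the balls of radius $cH^{-2/n}$ around the matrices $y^{-1}\gamma x$ counted by $\cN_{x,y}(H,\eta)$ are therefore disjoint. Each has volume $\gtrsim H^{-2n}$ in $M_n(\R)$. They all lie in the $2\eta$-neighborhood of $\Or(n)$, whose volume is $\lesssim\eta^{n(n+1)/2}$. This proves \eqref{e:reduced}, even with $\eps=0$.

\section{Proof of Theorem \ref{t:count}}\label{s:count}

We now take $D=M_n(\Q)$. The matrices $1+E_{12}/m$ with $H/2\leq m\leq H$ are spaced about $H^{-2}$ apart, so Lemma \ref{l:liouville} fails badly. We will show that the packing bound nevertheless survives on average along $\Or(n)$.

Write vectors of $\R^{2n}$ as pairs $(v,w)$ with $v,w\in\R^n$. For $t\geq0$ and a skew-symmetric $n\times n$ matrix $B$, put
$$a_t(v,w)=(e^tv,e^{-t}w),\qquad u_B(v,w)=(v+Bw,w).$$
These maps have determinant one and preserve the quadratic form $v\cdot w$. Let $\cB_r$ be the set of skew-symmetric matrices with entries in $[-r,r]$, and normalize the Lebesgue measure $dB$ so that $\cB_1$ has mass one. For a unimodular lattice $\Lambda\subset\R^{2n}$, let $\cM(\Lambda,R)$ be the number of its primitive subgroups of rank $n$ and covolume at most $R$.

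The Cayley transforms $k_B=(1+B)^{-1}(1-B)$ with $B\in\cB_{1/4}$ form a neighborhood of the identity in $\Or(n)$, and finitely many left translates of it cover $\Or(n)$. Absorbing the translation into $y$, we only have to count those $\gamma$ for which $\tilde\gamma=y^{-1}\gamma x$ is within $\eta$ of some $k_{B_0}$ with $B_0\in\cB_{1/4}$. Call their number $\cN$. Put $\eta=e^{-2t}$ and $\Lambda=M\Z^{2n}$, where
$$M(v,w)=c\,(y^{-1}v-x^{-1}w,\ y^{-1}v+x^{-1}w)$$
and $c>0$ makes $\Lambda$ unimodular. Note that $\Lambda$ stays in a compact set of lattices.

The integer points on the graph $\{(\gamma w,w):w\in\R^n\}$ form a primitive subgroup $W_\gamma\subset\Z^{2n}$ of rank $n$, which determines $\gamma$. They are the points $(\gamma x\xi,x\xi)$ with $\xi$ in a lattice of covolume $q(\gamma)/|\det x|\lesssim H$, and
$$a_tu_BM(\gamma x\xi,x\xi)=c\left(e^t(1+B)(\tilde\gamma-k_B)\xi,\ e^{-t}(\tilde\gamma+1)\xi\right).$$
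For $B\in B_0+\cB_{\eta/4}$ this vector has length $\lesssim e^{-t}|\xi|$, so $a_tu_BMW_\gamma$ has covolume at most $CHe^{-nt}$ for some $C\geq1$. Integrating over $B$ gives
$$\eta^{n(n-1)/2}\,\cN\lesssim\int_{\cB_{1/2}}\cM(a_tu_B\Lambda,CHe^{-nt})\,dB .$$
In the range of \eqref{e:reduced} we have $He^{-nt}\geq1$, and $(He^{-nt})^{2n}=H^{2n}\eta^{n^2}$. So \eqref{e:reduced}, and with it Theorem \ref{t:count}, follows from the next statement.

\begin{prop}\label{p:average}
For $\Lambda$ in a fixed compact set of unimodular lattices, $t\geq0$ and $R\geq1$,
$$\int_{\cB_{1/2}}\cM(a_tu_B\Lambda,R)\,dB\lesssim_\eps e^{\eps t}R^{2n+\eps}.$$
\end{prop}

We use the height functions of Eskin, Margulis and Mozes \cite{EMM}. Let $\alpha_k(\Lambda)^{-1}$ be the least covolume of a subgroup of rank $k$ in $\Lambda$, so that $\alpha_0=\alpha_{2n}=1$. By reduction theory, $\Lambda$ is the image of a lattice
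\begin{equation}\label{e:diagonal}
\ell_1\Z\oplus\dots\oplus\ell_{2n}\Z,\qquad0<\ell_1\leq\dots\leq\ell_{2n},\quad\ell_1\cdots\ell_{2n}=1,
\end{equation}
under a matrix from a fixed compact subset of $\GL_{2n}(\R)$. Let $F_k\subset\Lambda$ be the image of the first $k$ summands. From the Pl\"ucker coordinates in \eqref{e:diagonal} we see that $\alpha_k^{-1}\asymp\covol F_k\asymp\ell_1\cdots\ell_k$, and that a subgroup $W\not\subset F_k$ of rank $k$ satisfies
\begin{equation}\label{e:gap}
\frac{\covol W}{\covol F_k}\gtrsim\frac{\ell_{k+1}}{\ell_k}\asymp\frac{\alpha_k^2}{\alpha_{k-1}\alpha_{k+1}} .
\end{equation}

We will bound $\cM$ by products of the $\alpha_k$, and we will need the moment of $\alpha_k$ of order
$$s_k=n-1+|n-k|.$$
For a subspace $W\subset\R^{2n}$, let $J(g,W)$ be the factor by which $g$ multiplies volumes in $W$, with $J(g,0)=1$. The first lemma is an analogue for $\SO(n,n)$ of the contraction estimate in \cite{KKLM}.

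\begin{lemma}\label{l:contraction}
If $W$ has dimension $k$ with $0<k<2n$, then uniformly in $W$ and $t\geq0$,
$$\int_{\cB_1}J(a_tu_B,W)^{-s_k}\,dB\lesssim1 .$$
\end{lemma}

\begin{proof}
Let $g=a_tu_B$ and $\sigma(v,w)=(w,v)$. Since $\det g=1$ and $(g^{\top})^{-1}=\sigma g\sigma$, we have
\begin{equation}\label{e:dual}
J(g,W)=J(g,\sigma W^\perp).
\end{equation}
We may thus assume $k\leq n$, so that $s=s_k=2n-k-1$. Put $l=\min(k,s)=\min(k,n-1)$.

View an element of $W^s$ as a $2n\times s$ matrix $V=\binom PQ$, with singular values $\tau_1(V)\geq\tau_2(V)\geq\cdots$. Then $J(g,W)^{-s}$ is a constant multiple of the volume of $\{V\in W^s:\|gV\|\leq1\}$. On this set
$$\|P+BQ\|\leq e^{-t},\qquad\|V\|\lesssim e^t .$$
Fix $V$ and suppose that $B_0\in\cB_1$ satisfies the first condition. From $V=u_{-B_0}\binom{P+B_0Q}Q$ we get $e^t\tau_j(V)\lesssim1+e^t\tau_j(Q)$. Any other solution $B\in\cB_1$ has $\|(B-B_0)Q\|\leq2e^{-t}$. In an orthonormal basis of left singular vectors of $Q$, the $n-j$ entries of $B-B_0$ below the diagonal in column $j$ are therefore $\lesssim(1+e^t\tau_j(Q))^{-1}$. So the solutions $B$ have measure $\lesssim\prod_{j\leq l}(e^t\tau_j(V))^{-(n-j)}$.

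We now integrate over $V$ and rescale $V$ by $e^t$. As $2\sum_{j\leq l}(n-j)=ks$, the powers of $e^t$ cancel, and we are left with
$$\int_{\|V\|\lesssim1}\prod_{j\leq l}\tau_j(V)^{-(n-j)}\,dV .$$
The singular values of a real $k\times s$ matrix have joint density proportional to
$$\prod_{j\leq l}\tau_j^{|s-k|}\prod_{i<j\leq l}(\tau_i^2-\tau_j^2)\leq\prod_{j\leq l}\tau_j^{k+s-2j}=\prod_{j\leq l}\tau_j^{2n-1-2j}.$$
The total exponent of $\tau_j$ is $n-1-j\geq0$, so the integral is finite.
\end{proof}

The system of inequalities in \cite{EMM} combines all the $\alpha_k$ in one function, which would require $1/s_k$ to be concave in $k$. For $n\geq3$ it is not, and we treat each $\alpha_k$ separately with the help of an estimate for pairs of nested subspaces.

\begin{lemma}\label{l:flags}
Let $0<k<2n$, and let $W_i\subset W_j$ be subspaces of dimensions $i\leq k\leq j$, with $i<j$. Put $\theta=(j-k)/(j-i)$. Then uniformly in the subspaces and in $t\geq0$,
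$$\int_{\cB_1}\left(J(a_tu_B,W_i)^\theta J(a_tu_B,W_j)^{1-\theta}\right)^{-s_k}dB\lesssim1 .$$
\end{lemma}

\begin{proof}
We may assume $i<k<j$ by Lemma \ref{l:contraction}, and $k\leq n$ by \eqref{e:dual}. If $j\geq2n-k$, then $s_i,s_j\geq s_k$, and the claim follows from H\"older's inequality and Lemma \ref{l:contraction}. Here $J=1$ in dimensions $0$ and $2n$.

Otherwise $m=j-i$ is at most $2n-k-1=s_k$. An isomorphism $\bar g$ between Euclidean spaces of dimension $m$ maps the Grassmannian of $l$-planes of one onto that of the other, with Jacobian $|\det\bar g|^lJ(\bar g,U)^{-m}$ at $U$. Hence the mean of $J(\bar g,U)^{-m}$ is $|\det\bar g|^{-l}$. Apply this with $l=k-i$ to the map $W_j/W_i\to gW_j/gW_i$ induced by $g=a_tu_B$. We obtain
$$\left(J(g,W_i)^\theta J(g,W_j)^{1-\theta}\right)^{-m}=\int J(g,W)^{-m}\,dW,$$
where $dW$ is the uniform probability measure on the $k$-planes between $W_i$ and $W_j$. Raise this to the power $s_k/m\geq1$, use Jensen's inequality, and apply Lemma \ref{l:contraction} to each $W$.
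\end{proof}

\begin{lemma}\label{l:moments}
For $\Lambda$ in a fixed compact set, $0<k<2n$ and $t\geq0$,
$$\int_{\cB_{1/2}}\alpha_k(a_tu_B\Lambda)^{s_k}\,dB\lesssim_\eps e^{\eps t}.$$
\end{lemma}

\begin{proof}
Fix $\tau\geq1$, and let $\kappa\in(0,1)$ be small in terms of $\tau$. On the space of all unimodular lattices define
$$\beta_i=\kappa^{i(2n-i)}\alpha_i,\qquad\Phi=\max_{i\leq k\leq j,\ i<j}\beta_i^{\,\theta}\beta_j^{1-\theta},$$
with $\theta=(j-k)/(j-i)$. Then $\Phi\geq\kappa^{n^2}\alpha_k$, and $\log\Phi$ is the value at $k$ of the least concave majorant of $i\mapsto\log\beta_i$. The maximum is therefore attained at a pair of \emph{contact indices}, by which we mean indices where $\log\beta_i$ equals this majorant.

Let $\Lambda'$ be any unimodular lattice, with flag $(F_i)$ as above, and let $g=a_\tau u_B$ with $B\in\cB_1$. The map $g$ changes all covolumes by a factor between $C_\tau^{-1}$ and $C_\tau$, for some $C_\tau\geq1$. If $0<i<2n$ is a contact index of $g\Lambda'$, then $\beta_i^2\geq\beta_{i-1}\beta_{i+1}$ at $g\Lambda'$. So the quotient $\alpha_i^2/(\alpha_{i-1}\alpha_{i+1})$ is at least $\kappa^{-2}$ at $g\Lambda'$, and at least $C_\tau^{-4}\kappa^{-2}$ at $\Lambda'$. For $\kappa$ small enough, \eqref{e:gap} shows that every subgroup $W\not\subset F_i$ of rank $i$ in $\Lambda'$ has $\covol W>C_\tau^2\covol F_i$. Hence $gF_i$ has the least covolume in its rank, and
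$$\beta_i(g\Lambda')\leq\beta_i(\Lambda')\,J(g,\R F_i)^{-1}.$$
This also holds for $i=0$ and $i=2n$. It follows that
$$\Phi(g\Lambda')\leq\Phi(\Lambda')\max_{i\leq k\leq j,\ i<j}\left(J(g,\R F_i)^\theta J(g,\R F_j)^{1-\theta}\right)^{-1},$$
and by Lemma \ref{l:flags},
$$\int_{\cB_1}\Phi(a_\tau u_B\Lambda')^{s_k}\,dB\leq C\,\Phi(\Lambda')^{s_k},$$
with $C$ depending only on $n$.

We iterate this inequality $m$ times. We have $a_\tau u_{B_m}\cdots a_\tau u_{B_1}=a_{m\tau}u_{B_1+B'}$, where $B'=\sum_{i=2}^me^{-2(i-1)\tau}B_i\in\cB_{1/2}$. For fixed $B'$, the matrices $B_1+B'$ with $B_1\in\cB_1$ cover $\cB_{1/2}$. Thus
$$\int_{\cB_{1/2}}\Phi(a_{m\tau}u_B\Lambda)^{s_k}\,dB\leq C^m\Phi(\Lambda)^{s_k}.$$
Choose $\tau$ so that $C\leq e^{\eps\tau}$, and $m=\lfloor t/\tau\rfloor$.
\end{proof}

It remains to express $\cM$ in terms of the $\alpha_k$. We build the subgroups one vector at a time, as in the counting arguments of \cite{Sch,Thu}.

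\begin{lemma}\label{l:subgroups}
For every unimodular lattice $\Lambda\subset\R^{2n}$ and $R\geq1$,
$$\cM(\Lambda,R)\lesssim_\eps(R\alpha_n)^\eps R^{2n}\max_{0\leq i<n<j\leq2n}\alpha_i^{\,j-n}\alpha_j^{\,n-i}.$$
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is the lattice \eqref{e:diagonal}, so that $\alpha_k=(\ell_1\cdots\ell_k)^{-1}\geq1$. It suffices to count the subgroups $W\neq F_n$. Let $i_k$ be the least index for which $W_k=W\cap F_{i_k}$ has rank $k$, and put $W_0=0$. Then $i_1<\dots<i_n$ and $i_n>n$.

A generator of $W_k/W_{k-1}$ has a non-zero $i_k$-th coordinate, and this coordinate vanishes on $W_{k-1}$. Its length in the quotient lattice $F_{i_k}/W_{k-1}$ therefore lies in $[x_k\ell_{i_k},2x_k\ell_{i_k})$ for some $x_k\in\{1,2,4,\dots\}$. We have $x_k=1$ if $i_k=k$, and
\begin{equation}\label{e:product}
\prod_kx_k\ell_{i_k}\leq\covol W\leq R .
\end{equation}
In particular $\prod x_k\leq R\alpha_n$, so there are $\lesssim_\eps(R\alpha_n)^\eps$ possibilities for the numbers $i_k,x_k$. We fix one.

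Given $W_{k-1}$, the lattice $F_{i_k}/W_{k-1}$ has rank $i_k-k+1$ and covolume $(\alpha_{i_k}\covol W_{k-1})^{-1}$. It is generated by vectors of length at most $\ell_{i_k}$. So the number of choices for $W_k$ is
$$\lesssim(x_k\ell_{i_k})^{i_k-k+1}\,\alpha_{i_k}\prod_{l<k}x_l\ell_{i_l}.$$
Put $e_k=i_k+n+1-2k$, and let $e=e_{k_0}>0$ be the largest $e_k$ among the indices with $i_k>k$. By \eqref{e:product}, the number of choices for $W$ is
\begin{equation}\label{e:cell}
\lesssim\prod_k\alpha_{i_k}(x_k\ell_{i_k})^{e_k}\leq R^e\prod_k\alpha_{i_k}\ell_{i_k}^{\,e_k-e}.
\end{equation}

If $e_k\leq e$, then lowering $i_k$ (and hence $e_k$) by one multiplies the $k$-th factor on the right by $(\ell_{i_k}/\ell_{i_k-1})^{e-e_k+1}\geq1$. We may therefore lower $i_k$ to $k$ for $k<k_0$, and to $i_{k_0}+k-k_0$ for $k>k_0$. Put $i=k_0-1$ and $j=i_{k_0}+n-k_0$, so that $0\leq i<n<j\leq2n$ and $e=j-i$. Since $\ell_l^{-1}=\alpha_l/\alpha_{l-1}$, the last product in \eqref{e:cell} becomes
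$$\prod_{l=1}^i\frac{\alpha_l^{\,e-n+l}}{\alpha_{l-1}^{\,e-n+l-1}}\ \prod_{l=i_{k_0}}^j\frac{\alpha_l^{\,l-i_{k_0}+1}}{\alpha_{l-1}^{\,l-i_{k_0}}}=\alpha_i^{\,j-n}\alpha_j^{\,n-i}.$$
As $e\leq2n$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:average}]
We have $\alpha_n(a_tu_B\Lambda)\lesssim e^{nt}$. By Lemma \ref{l:subgroups}, it is enough to show that $\alpha_i^{\,j-n}\alpha_j^{\,n-i}$, evaluated at $a_tu_B\Lambda$, has integral $\lesssim_\eps e^{\eps t}$ whenever $i<n<j$.

If $i=0$ or $j=2n$, the product is $1$ or $\alpha_k^n$ with $k\neq n$. Then $s_k\geq n$ and Lemma \ref{l:moments} applies. Otherwise $s_i=2n-1-i$ and $s_j=j-1$ are both at least $j-i$, so that
$$\frac{j-n}{s_i}+\frac{n-i}{s_j}\leq1 .$$
We conclude by H\"older's inequality and Lemma \ref{l:moments}.
\end{proof}

\section{Joint eigenfunctions on $X$}\label{s:sup}

From now on $D$ is either kind of algebra, and we may assume that $\lambda$ is large. We put
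\begin{equation}\label{e:parameters}
N=\frac{n(n-1)}2,\qquad\eta=\lambda^{-\frac n{2(n+2)}},\qquad H=\eta^{-n/2}=\lambda^{\frac{n^2}{4(n+2)}}.
\end{equation}
For $x,y\in S$, let $h(x,y)=(h_1\geq\dots\geq h_n)$ be the logarithms of the singular values of $x^{-1}y$, normalized to have sum zero. Then $\dist(x,y)=\max|h_i|$ is an invariant metric, and each $h_i$ is $1$-Lipschitz in each variable. Let $B(x)$ be the ball of radius $\eta/2$ around $x$. Since $\dim S=(n-1)(n+2)/2$, its volume is $v\asymp\lambda^{-N/2}$. We define $f_x\in L^2(X)$ by
$$f_x=v^{-1/2}\sum_{\gamma\in\Gamma}\mathbf 1_{B(\gamma x)} .$$

\subsection{Sarnak's bound at many points}

The Hecke operators play no role in this subsection. Its goal is the following estimate, which says that $\eta$-separated points have to share Sarnak's bound among themselves.

\begin{prop}\label{p:points}
Let $\psi$ be a joint eigenfunction of the invariant differential operators on $X$, with $\|\psi\|_2=1$ and Laplace eigenvalue $\lambda^2$. For any finite family of points $x_i\in S$ and weights $c_i\geq0$,
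$$\sum_ic_i|\psi(x_i)|\lesssim\lambda^{N/2}\Big\|\sum_ic_if_{x_i}\Big\|_2 .$$
\end{prop}

The proof superposes copies of a reproducing kernel centered at the $x_i$, as in \cite{IS} and, for separated orbits on the sphere, in \cite{BLM}. It requires the decay of the spherical functions $\varphi_\nu$. For $\nu$ away from the walls, Lemma \ref{l:spherical} below is due to Marshall \cite{Mar16}, building on \cite{DKV}; see \cite{BP,Li,BMMP} for estimates near the walls. We give a direct proof of the form that we need.

For $\nu,h\in\R^n$, identified with diagonal matrices, write
$$\Pi(\nu)=\prod_{i<j}|\nu_i-\nu_j|,\qquad\omega_{ij}=(1+\lambda|h_i-h_j|)^{-1/2}.$$

\begin{lemma}\label{l:measure}
Let $R>0$. The set of $\kappa\in\SO(n)$ such that $|(\kappa^{-1}\nu\kappa)_{ij}|\leq R\omega_{ij}$ for all $i<j$ has Haar measure $\mathbf p$ satisfying
$$\Pi(\nu)\,\mathbf p\lesssim\prod_{i<j}R\omega_{ij}.$$
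\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Recall that in the coordinates $\xi=\kappa^{-1}\nu\kappa$, Lebesgue measure on symmetric matrices is a multiple of $\Pi(\nu)\,d\nu\,d\kappa$. Let $r=\min_{i<j}R\omega_{ij}$. Split the indices into two non-empty blocks by cutting the numbers $h_i$ at their largest gap. Then $R\omega_{ij}\asymp r$ when $i$ and $j$ lie in different blocks.

Let $E$ be the set of matrices $\xi=\kappa^{-1}\nu'\kappa$ with $\kappa$ as in the statement and $\max|\nu_i'-\nu_i|\leq r$. The mean of the absolute value of a polynomial of bounded degree over a cube is at least a constant times its absolute value at the center. Hence $\vol E\gtrsim r^n\Pi(\nu)\,\mathbf p$.

On the other hand, every $\xi\in E$ has $|\xi_{ij}|\leq2R\omega_{ij}$ for $i\neq j$. In particular it is within $O(r)$ of its block diagonal part, so each eigenvalue of a diagonal block is within $O(r)$ of some $\nu_i$. By the induction hypothesis, the block with index set $I$ ranges over a set of volume $\lesssim r^{|I|}\prod_{i<j\in I}R\omega_{ij}$. Including the entries outside the two blocks, we get $\vol E\lesssim r^n\prod_{i<j}R\omega_{ij}$.
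\end{proof}

\begin{lemma}\label{l:spherical}
Let $\lambda\geq1$, and let $\nu,h\in\R^n$ have sum zero, with $|\nu|\leq\lambda$ and $\max|h_i|\leq1$. Then
$$\Pi(\nu)\,|\varphi_\nu(e^h)|\lesssim\lambda^N\prod_{i<j}\omega_{ij}.$$
\end{lemma}

\begin{proof}
For $k\in\SO(n)$, write the Iwasawa decomposition as $ke^h=\mathbf n\,e^{A}\kappa$, with $\mathbf n$ upper unipotent, $A$ diagonal and $\kappa\in\SO(n)$. The map $k\mapsto\kappa$ is a diffeomorphism with Jacobian $\asymp1$. Harish-Chandra's formula reads
$$\varphi_\nu(e^h)=\int_{\SO(n)}e^{iF(k)}b(k)\,dk,\qquad F=\tr(\nu A),$$
where all derivatives of $b=e^{\rho(A)}$ are bounded. Put $\xi=\kappa^{-1}\nu\kappa$, and regard $R_{ij}=E_{ij}-E_{ji}$ as a left-invariant vector field in $k$. We have
$$ke^{sR_{ij}}e^h=\mathbf n\,e^Ae^{s\kappa Z\kappa^{-1}}\kappa,\qquad Z=\cosh(h_i-h_j)R_{ij}-\sinh(h_i-h_j)(E_{ij}+E_{ji}).$$
Splitting $\kappa Z\kappa^{-1}$ into its strictly upper triangular, diagonal and skew-symmetric parts gives
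\begin{align*}
R_{ij}F&=\tr(\xi Z)=-2\sinh(h_i-h_j)\,\xi_{ij},\\
R_{ij}\xi&=\cosh(h_i-h_j)\,[\xi,R_{ij}]+\sinh(h_i-h_j)\,[\xi,C_{ij}],
\end{align*}
where $C_{ij}(k)$ is a matrix that is bounded together with all its derivatives.

We rescale by setting
$$Y_{ij}=\omega_{ij}R_{ij},\qquad u_{ab}=\frac{\xi_{ab}}{\lambda\omega_{ab}},\qquad\langle u\rangle=\Big(1+\sum_{a,b}u_{ab}^2\Big)^{1/2}.$$
The triangle inequality gives $\omega_{ai}\omega_{ij}\leq\omega_{aj}$. So the first term of $R_{ij}\xi$ contributes to $Y_{ij}u_{ab}$ a linear combination of the entries of $u$ with bounded coefficients. Moreover $\omega_{ij}|h_i-h_j|\lesssim\lambda^{-1/2}\lesssim\omega_{ab}$, so the second term contributes a function that is bounded together with all its derivatives. By induction, every iterated $Y$-derivative of $u_{ab}$ is $O(\langle u\rangle)$.

Next, $Y_{ij}F=c_{ij}u_{ij}$ for constants $c_{ij}$ with $|c_{ij}|\asymp\lambda|h_i-h_j|\omega_{ij}^2\leq1$. If $\lambda|h_i-h_j|\geq1$ then $|c_{ij}|\asymp1$. In the opposite case, which includes $i=j$, we have $u_{ij}=O(1)$. Hence $G=1+\sum_{i<j}(Y_{ij}F)^2\asymp\langle u\rangle^2$. The operator
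$$G^{-1}\Big(1-\sqrt{-1}\sum_{i<j}(Y_{ij}F)\,Y_{ij}\Big)$$
fixes $e^{iF}$, and its coefficients and all their $Y$-derivatives are $O(\langle u\rangle^{-1})$. Integrating by parts $N+1$ times, we get
$$|\varphi_\nu(e^h)|\lesssim\int_{\SO(n)}\langle u\rangle^{-N-1}\,d\kappa .$$
Now apply Lemma \ref{l:measure} with $R=2^m\lambda$ to the region $\langle u\rangle\leq2^m$, and sum over $m\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:points}]
We use the following standard facts on the spherical transform \cite[Ch.~IV]{Hel}. The spectral parameter $\mu$ of $\psi$ has bounded imaginary part, and $|\mu|\lesssim\lambda$. A smooth kernel $K_0(x,y)$ that depends only on $h(x,y)$ and has bounded support in $h$ acts on $\psi$ by the scalar $\widehat K_0(\mu)$. The transforms $\widehat K_0$ of such kernels are exactly the symmetric Paley--Wiener functions, with the exponential type controlling the support. Finally, the Plancherel density is $\lesssim\Pi(\nu)$.

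Let $\chi$ be the Fourier transform of a smooth function of integral one and small support on $\{\sum h_i=0\}$, and put
$$\widehat K_0(\nu)=\sum_{\sigma\in S_n}\chi\big(\delta(\sigma\nu-\mu)\big).$$
There is $A>1$ such that, for $\zeta$ with bounded imaginary part, $\chi(\zeta)$ is within $1/(2\,n!)$ of $1$ when $|\zeta|\leq1/A$, and within $1/(2\,n!)$ of $0$ when $|\zeta|\geq A$. By the pigeonhole principle we can choose $\delta=A^{-2m}$ with $0\leq m\leq n!$ so that no number $\delta|\sigma\mu-\mu|$ lies in $(1/A,A)$. Then $|\widehat K_0(\mu)|\geq1/2$.

Let $K(x,x')=\int_SK_0(x,y)\overline{K_0(x',y)}\,dy$. This kernel is supported in $\dist\leq1$, and its transform is $|\widehat K_0(\nu)|^2$ for real $\nu$. Spherical inversion and Lemma \ref{l:spherical}, applied with $\lambda+|\nu|$ in place of $\lambda$, give
\begin{equation}\label{e:kernel}
|K|\lesssim\lambda^N\prod_{i<j}\big(1+\lambda(h_i-h_j)\big)^{-1/2}.
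\end{equation}
We have $\widehat K_0(\mu)\psi(x)=\int_X\sum_{\gamma\in\Gamma}K_0(x,\gamma y)\psi(y)\,dy$. Summing over the $x_i$ with suitable phases and applying the Cauchy--Schwarz inequality,
\begin{equation}\label{e:CS}
\Big(\sum_ic_i|\psi(x_i)|\Big)^2\leq4\sum_{i,j}c_ic_j\sum_{\gamma\in\Gamma}|K(x_i,\gamma x_j)| .
\end{equation}

We now smooth the majorant \eqref{e:kernel} at scale $\eta$. Define a symmetric kernel by
$$w(x,y)=\mathbf 1_{\dist(x,y)\leq2}\prod_{h_i-h_j>4\eta}\big(\lambda(h_i-h_j)\big)^{-1/2}.$$
If $x'\in B(x)$ and $y'\in B(y)$, the differences $h_i-h_j$ change by at most $2\eta$ from $(x,y)$ to $(x',y')$, and so $|K(x,y)|\lesssim\lambda^Nw(x',y')$. Average this over $x',y'$ and put $f=\sum c_if_{x_i}$. By Schur's test, the right side of \eqref{e:CS} is
$$\lesssim\frac{\lambda^N}v\int_X\int_Sw(x,y)f(x)f(y)\,dy\,dx\leq\frac{\lambda^N}v\,\|f\|_2^2\int_Sw(x,y)\,dy .$$
(A similar return to the spectral side after taking absolute values is used in \cite{BHMM}.) Since $v\asymp\lambda^{-N/2}$, it remains to show that the last integral is $\lesssim\lambda^{-N/2}$.

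In polar coordinates the volume element is $\asymp\prod_{i<j}(h_i-h_j)\,dh$ on the support of $w$. Divide $h_1\geq\dots\geq h_n$ into clusters by cutting at all gaps larger than $4\eta$. A pair of indices in different clusters contributes a factor $O(\lambda^{-1/2})$ to the integrand. A cluster of size $m$ contributes $O(\eta)$ for each of its pairs, and confines $m-1$ variables to intervals of length $4\eta$. Its total contribution is
$$\lesssim\eta^{(m-1)(m+2)/2}\leq\lambda^{-m(m-1)/4},$$
by \eqref{e:parameters} and $m/(m+2)\leq n/(n+2)$. This is again $\lambda^{-1/2}$ for each pair, and there are $N$ pairs in all.
\end{proof}

\subsection{The improvement for Hecke eigenfunctions}

Fix a point $z$ in a compact subset of $S$ and write $f=f_z$. All indices of Hecke operators are understood to be coprime to the discriminant of $D$. We recall the following facts \cite{Tam}, \cite[Ch.~3]{Shi}.
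\begin{itemize}
\item The $T_m$ are bounded on $L^2(X)$. They commute with each other and with their adjoints, and $T_{mm'}=T_mT_{m'}$ if $(m,m')=1$.
\item The number $d(m)$ of left, or of right, $\cO^\times$-cosets in $\cO(m)$ is multiplicative. The quotient $d_0(m)=d(m)/m^{n-1}$ satisfies $d_0(m)\lesssim_\eps m^\eps$, and $1\leq d_0(p)\leq2$ for primes $p$.
\item The power series $\sum_{j\geq0}T_{p^j}Z^j$ is the inverse of a polynomial of degree $n$ in $Z$.
\end{itemize}

The operator $T_{m'}^*T_m$ is $(mm')^{-(n-1)/2}$ times the sum of the translations by $ab^{-1}$, with $a\in\cO^\times\backslash\cO(m)$ and $b\in\cO(m')/\cO^\times$. A coset $\cO^\times\gamma$ with $|\det\gamma|=m/m'$ occurs once for each $b$ such that $\gamma b\in\cO$. Its multiplicity is thus
\begin{equation}\label{e:multiplicity}
d\big(m'/q(\gamma)\big)\quad\text{if }q(\gamma)\mid m',\qquad0\quad\text{otherwise}.
\end{equation}
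Let $U_m$ be $m^{-(n-1)}$ times the sum of the translations by the cosets $\cO^\times\gamma$ with $|\det\gamma|=1$ and $q(\gamma)=m$. Then \eqref{e:multiplicity} gives
\begin{equation}\label{e:U}
T_m^*T_m=\sum_{k\mid m}d_0(m/k)\,U_k .
\end{equation}
By Dirichlet inversion, $U_m$ is self-adjoint and multiplicative in $m$, and $U_p=T_p^*T_p-d_0(p)$. The last relation is the one behind the amplifiers of \cite{IS,HNRR}.

\begin{lemma}\label{l:returns}
All the terms in the following sums are non-negative, and
\begin{align}
\sum_{m\leq H}\langle U_mf,f\rangle&\lesssim_\eps H^\eps,\label{e:r1}\\
\|T_mf\|_2^2&\lesssim_\eps H^\eps&&\text{for }m\leq H,\label{e:r2}\\
\sum_{\substack{L/C\leq m,m'\leq L\\ (m,m')=1}}\langle T_mf,T_{m'}f\rangle&\lesssim_{C,\eps}L^{2/n}H^\eps&&\text{for }1\leq L\leq H,\ C\geq1.\label{e:r3}
\end{align}
\end{lemma}

\begin{proof}
Let $A$ be a Hecke operator that sums the translations by the cosets $\cO^\times\gamma$ with coefficients $\tau(\gamma)\geq0$. Since $\langle u,f_x\rangle=v^{-1/2}\int_{B(x)}u$ for all $u\in L^2(X)$, we have
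\begin{equation}\label{e:unfold}
A^*f=\sum_{\gamma\in\cO^\times\backslash D^\times}\tau(\gamma)f_{\gamma z},\qquad0\leq\langle Af,f\rangle\leq\sum_{\substack{\gamma\in D^\times\\ \dist(z,\gamma z)\leq\eta}}\tau(\gamma).
\end{equation}
If $\dist(z,\gamma z)\leq\eta$, then $|\det\gamma|^{-1/n}z^{-1}\gamma z$ is within $O(\eta)$ of $\Or(n)$. For $L\leq H$ we have $\eta\leq L^{-2/n}$. So for $c\asymp1$, Theorem \ref{t:count} with $x=z$ and $y=cz$ gives
\begin{equation}\label{e:returns}
\#\Big\{\gamma:\ q(\gamma)\leq L,\ \dist(z,\gamma z)\leq\eta,\ \big||\det\gamma|^{1/n}-c\big|\leq L^{-2/n}\Big\}\lesssim_\eps L^{n-1+\eps}.
\end{equation}
(For bounded $L$ this is trivial.) Taking $c=1$ and summing over dyadic $L$ proves \eqref{e:r1}. Together with \eqref{e:U}, this gives \eqref{e:r2}.

If $(m,m')=1$ and $|\det\gamma|=m/m'$, then $m'$ divides $q(\gamma)$, because $q(\gamma)\det\gamma$ is an integer. By \eqref{e:multiplicity}, each $\gamma$ therefore occurs at most once in \eqref{e:r3}, with $q(\gamma)=m'\leq L$ and with coefficient $\lesssim_CL^{-(n-1)}$. We finish by applying \eqref{e:returns} to $O_C(L^{2/n})$ values of $c$.
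\end{proof}

The usual amplifier would be $\sum U_p$ over primes $p\asymp H^{1/2}$. Its square contains the terms $U_p^2$, in which some cosets have multiplicities too large for \eqref{e:returns} to be useful. We take instead a high power of a sum over small primes, for which these terms can be controlled by \eqref{e:r2}.

\begin{prop}\label{p:amplifier}
Let $r\geq1$ be an integer, define $P$ by $(2P)^{2r+n}=H$, and let $\cP$ be a set of primes in $[P,2P]$. Suppose that either $V_p=T_p$ for all $p\in\cP$, or $V_p=U_p$ for all $p\in\cP$. Then $A=\sum_{p\in\cP}V_p$ satisfies
$$\|A^rf\|_2^2\lesssim_{r,\eps}P^rH^\eps .$$
\end{prop}

\begin{proof}
The $T_m$ generate a commutative $C^*$-algebra, so inequalities between its self-adjoint elements can be checked on its characters. We use two such inequalities.

The first is familiar from the theory of superorthogonal sums \cite{Pis,GPRY}. For complex numbers $z_p$, put $Z=\sum z_p$ and $Q=\sum|z_p|^2$, and consider the real number
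$$\Sigma=\sum_{p_1,\dots,p_{2r}\text{ distinct}}z_{p_1}\cdots z_{p_r}\overline{z_{p_{r+1}}\cdots z_{p_{2r}}} .$$
Remove the distinctness condition by inclusion--exclusion over the partitions of $\{1,\dots,2r\}$. A block of size one gives $Z$ or $\overline Z$, and a block of size $b\geq2$ gives a sum bounded by $Q^{b/2}$. So $\Sigma=|Z|^{2r}+O_r\big(\sum_{b=2}^{2r}|Z|^{2r-b}Q^{b/2}\big)$, and Young's inequality yields $|Z|^{2r}\leq2\Sigma+C_rQ^r$. Replacing $z_p$ by $V_p$ and using H\"older's inequality on $Q^r$, we get
\begin{equation}\label{e:split}
\|A^rf\|_2^2\leq2\langle\Sigma f,f\rangle+C_r|\cP|^{r-1}\sum_{p\in\cP}\|V_p^rf\|_2^2 .
\end{equation}
If $V_p=U_p$, then $\Sigma$ is $(2r)!$ times a sum of distinct operators $U_m$ with $m\leq H$, and \eqref{e:r1} applies. If $V_p=T_p$, then $\Sigma$ is $(r!)^2$ times a sum of operators $T_{m'}^*T_m$ over distinct coprime pairs $m,m'\in[P^r,(2P)^r]$, and \eqref{e:r3} applies. In both cases $\langle\Sigma f,f\rangle\lesssim P^{2r/n}H^\eps\leq P^rH^\eps$.

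The second inequality bounds the Satake parameters by $n$ consecutive Hecke eigenvalues, as in \cite{Blo}. Let $t_j$ be the value of $T_{p^j}$ at a character, so that
$$\sum_{j\geq0}t_jZ^j=\prod_{i=1}^n(1-\zeta_iZ)^{-1}$$
for some complex numbers $\zeta_i$. Put $\varrho=\max|\zeta_i|$. The $t_j$ satisfy a linear recurrence of order $n$. If $n$ consecutive ones vanish, the series is therefore a polynomial, which forces $\varrho=0$. As $t_j$ is homogeneous of degree $j$ in the $\zeta_i$, compactness of the set $\{\varrho=1\}$ gives
$$\varrho^{4r}\lesssim_r\sum_{j=2r}^{2r+n-1}|t_j|^2\qquad\text{for }\varrho\geq1 .$$
The value of $V_p$ is $O(1+\varrho^2)$ in both cases. Since $p^{2r+n-1}\leq H$, we conclude from \eqref{e:r2} that
$$\|V_p^rf\|_2^2\lesssim_r\|f\|_2^2+\sum_{j=2r}^{2r+n-1}\|T_{p^j}f\|_2^2\lesssim_{r,\eps}H^\eps .$$
Inserting this in \eqref{e:split} completes the proof.
\end{proof}

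\begin{proof}[Proof of Theorem \ref{t:sup}]
Fix $r$ and let $P$ be as in Proposition \ref{p:amplifier}. If $T_p\psi=t\psi$, then $U_p\psi=(|t|^2-d_0(p))\psi$, because $T_p$ is normal. At least one of these two eigenvalues has absolute value $\geq1/2$. So for one of the two choices of $V_p$ there is a set $\cP$ of $\gtrsim P/\log P$ primes in $[P,2P]$ for which
$$V_p|\psi|\geq|V_p\psi|\geq\tfrac12|\psi|$$
at every point. Here we used that $V_p$ has non-negative coefficients. For the same reason we can iterate, and obtain $A^r|\psi|\geq(|\cP|/2)^r|\psi|$.

We apply Proposition \ref{p:points} to the points $\gamma z$, weighted by the coefficients of $A^r$. By \eqref{e:unfold}, the normality of $A$ and Proposition \ref{p:amplifier},
$$(|\cP|/2)^r\,|\psi(z)|\leq(A^r|\psi|)(z)\lesssim\lambda^{N/2}\|(A^*)^rf\|_2\lesssim_{r,\eps}\lambda^{N/2}P^{r/2}H^\eps .$$
Hence, uniformly for $z$ in a compact set,
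$$|\psi(z)|\lesssim_{r,\eps}\lambda^{N/2}H^{-\frac r{4r+2n}+\eps}.$$
The exponent $r/(4r+2n)$ tends to $1/4$ as $r\to\infty$, and $H^{1/4}=\lambda^{\delta_n}$ by \eqref{e:parameters}. Taking $r$ large in terms of $\eps$ proves the theorem.
\end{proof}

\begin{remark}
The same bound holds for Hecke--Maass forms on $\SL_n(\Z)$, or on $\Gamma_0(M)$ with $M$ fixed, which is the setting of \cite{BM}. For $p\nmid M$, the operators $T_p$ and $U_p$ of the smaller group are sums over particular representatives of the same cosets. So the $\Gamma$-invariant function $\Psi(x)=\max_{\gamma\in\Gamma}|\psi(\gamma x)|$ satisfies $V_p\Psi\geq\Psi/2$. Proposition \ref{p:points} also holds for $\Psi$: move each $x_i$ to a point of its orbit where the maximum is attained, and enlarge the sum in \eqref{e:CS} to all of $\Gamma$. The last proof then applies with $\Psi$ in place of $|\psi|$.
\end{remark}

\end{document}
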